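\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathbf e}
\newcommand{\1}{\mathbf 1}
\newcommand{\V}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\K}{\mathcal K}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\var}{Var}

\title{\bf\Large Edge eigenvectors of Erd\H os--R\'enyi graphs\\ across the localization transition}
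\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the joint law of the top nontrivial eigenvectors of $\mathbf G(N,d/N)$, in all deterministic directions orthogonal to the constants, for $b_*\log N-O(\log\log N)\le d\le N/2$, where $b_*=1/(\log4-1)$. In this range they behave like independent standard Gaussian vectors if and only if $d\ge b_*(\log N-(\frac12+o(1))\log\log N)$. For $d=b_*(\log N-(\frac12+t)\log\log N)$ with $t>0$, the rescaled entries are still Gaussian, but their variance drops to $\exp(-t/(b_*\log2))$. The missing mass is spread over all polynomial scales according to an exponential law, and the variance of a projection depends explicitly on how spread out the test vector is.
\end{abstract}

\section{Introduction}

Let $b_*:=1/(\log 4-1)\approx2.59$ and $\e:=N^{-1/2}(1,\dots,1)^T$. We study the following matrix.

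\begin{definition}[Rescaled adjacency matrix]
Let $\mathcal A$ be the adjacency matrix of $\mathbf G(N,p)$, where $d:=Np$ satisfies $2\log N\le d\le N/2$. Its diagonal entries either all vanish or are independent Bernoulli$(p)$ variables. Set
\[
H:=\frac{\mathcal A-\E\mathcal A}{\sqrt{d(1-p)}},\qquad f:=\sqrt{\frac d{1-p}},\qquad A:=H+f\e\e^T .
\]
\end{definition}

The matrices $A$ and $\mathcal A$ have the same eigenvectors. We write $\lambda_1\ge\dots\ge\lambda_N$ for the eigenvalues of $A$, and choose $u_1,\dots,u_N$ uniformly among the corresponding orthonormal eigenbases. For a simple spectrum this amounts to choosing random signs. Let $\mathbb S_\perp$ be the set of unit vectors orthogonal to $\e$, and let $\mathbf z_1,\mathbf z_2,\dots$ be independent standard Gaussian vectors in $\R^N$.

He, Huang and Wang \cite[Theorem 1.2]{HHW} proved that for $d\ge N^\tau$, with $\tau>0$ fixed, the projections of $\sqrt Nu_2,\dots,\sqrt Nu_{k+1}$ on directions in $\mathbb S_\perp$ behave like those of $\mathbf z_1,\dots,\mathbf z_k$. They single out $b_*\log N<d<(\log N)^C$ as a difficult range. The constant $b_*$ comes from the work of Alt, Ducatez and Knowles. All eigenvectors are delocalized for $d\ge(b_*+\tau)\log N$ \cite{ADK2}, whereas the edge eigenvectors are localized for $d\le(b_*-(\log N)^{-\xi})\log N$, with $\xi>0$ small \cite{ADK3}.

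We determine the law of the edge eigenvectors on the whole delocalized side and through the transition, which turns out to occupy a window of width $\log\log N$. Define
\[
\theta:=\frac{\big(\log N-\frac12\log\log N-d/b_*\big)_+}{b_*\log 2\,\log\log N},\qquad
v^\theta(x):=v(x)\big(1\vee Nv(x)^2\big)^{-\theta/(2\log N)}\quad(v\in\R^N).
\]

\begin{theorem}[Law of the edge eigenvectors]\label{main}
Fix $k\ge1$ and $C_0>0$, and suppose that $b_*\log N-C_0\log\log N\le d\le N/2$. Then
\[
\E\exp\bigg(\ii\sum_{a,b=1}^kt_{ab}\sqrt N\langle v_b,u_{a+1}\rangle\bigg)
=\E\exp\bigg(\ii\sum_{a,b=1}^kt_{ab}\langle v_b^\theta,\mathbf z_a\rangle\bigg)+o(1),
\]
uniformly in deterministic $v_1,\dots,v_k\in\mathbb S_\perp$ and $t_{ab}\in[-C_0,C_0]$.
\end{theorem}

For example, a test vector spread evenly over $N^\alpha$ vertices sees the variance $e^{-\theta(1-\alpha)}$.

\begin{corollary}\label{cor}
(i) In the range of Theorem \ref{main}, its conclusion holds with $v_b$ in place of $v_b^\theta$ if and only if $d\ge b_*\big(\log N-(\frac12+o(1))\log\log N\big)$. This includes all $b_*\log N\le d\le N/2$.

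(ii) Let $d=b_*(\log N-(\frac12+t)\log\log N)$ with $t\ge0$ fixed. Then the entries $\sqrt Nu_{a+1}(x)$, $1\le a,x\le k$, converge jointly to independent centered Gaussians of variance $\exp(-t/(b_*\log2))$.
\end{corollary}

The second main result locates the missing mass.

\begin{theorem}[Mass profile]\label{profile}
In the range of Theorem \ref{main}, let $u=\sum_{a=1}^kc_au_{a+1}$, where $(c_a)$ is a fixed unit vector. For fixed $\alpha\in(0,1)$ and $M\ge1$,
\begin{align}
\sum_xu(x)^2\,\1\big(u(x)^2\ge N^{-\alpha}\big)&=1-e^{-\theta\alpha}+o_\P(1),\label{p1}\\
\sum_xu(x)^2\,\1\big(Nu(x)^2\ge M^2\big)&=1-e^{-\theta}+O(M^{-1/2})+o_\P(1).\label{p2}
\end{align}
\end{theorem}

The picture behind these formulas is simple. The diameter of the graph is about $R:=\log N/\log d$, and inside the window the largest degree is about $(2+\theta/R)d$. A vertex of this degree emits a wave whose mass on the sphere of radius $r$ is proportional to $e^{-\theta r/R}$. After $R$ steps the wave has filled the graph, and the remaining fraction $e^{-\theta}$ of its mass becomes a Gaussian background.

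The method of \cite{HHW} relies on rigidity and level repulsion on the scale $N^{-2/3}$. We use the Green function only at distance $N^{-c}$ from the real axis, with $c$ small. This is possible because our estimates hold for all approximate eigenvectors at once. The basic one is the following. Let $D_x$ be the number of neighbours $y\neq x$ of $x$, and let
\[
\V_\kappa:=\{x:|D_x/d-1|>1-\kappa\}.
\]
We write $\phi_U$ for the restriction of a vector $\phi$ to a set $U$, extended by zero.

\begin{theorem}[Flatness]\label{flat}
Fix $\kappa\in(0,1)$, and let $K$ be the absolute constant in \eqref{norm} below. There are $\gamma,c,C>0$ such that the following holds with probability $1-O(N^{-c})$. If $\phi\in\R^N$ and $\lambda\in[-K,K]$ satisfy $\|\phi\|\le2$ and $\|(A-\lambda)\phi\|+\|\phi_{\V_\kappa}\|\le N^{-\kappa}$, then
\begin{equation}\label{eqflat}
\|\phi_U\|\le C(|U|/N)^\gamma\qquad\text{for all }U\subset\{1,\dots,N\}.
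\end{equation}
\end{theorem}

A comparison with the GOE shows that flat approximate eigenvectors have Gaussian entries. Above the threshold this gives a result for the entire spectrum.

\begin{theorem}[All eigenvectors]\label{all}
Fix $k$, and let $i_1,\dots,i_k\in\{2,\dots,N\}$ be distinct and deterministic.

(i) If $\theta\to0$, then Theorems \ref{main} and \ref{profile} hold with $u_{i_a}$ in place of $u_{a+1}$.

(ii) If $d\ge(b_*+\tau)\log N$ with $\tau>0$ fixed, then there are $c>0$ and a coupling such that $\E\langle v,\sqrt Nu_{i_a}-\mathbf z_a\rangle^2=O(d^{-c})$, uniformly in $a\le k$ and $v\in\mathbb S_\perp$.
\end{theorem}

\begin{remark}
For Erd\H os--R\'enyi graphs, Theorem \ref{all}(ii) contains \cite[Theorem 1.2]{HHW}, including its polynomial rate. That theorem also allows entries that are not identically distributed. We do not cover this case, because we use exchangeability. Inside the window we prove no rate.
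\end{remark}

\subsection*{Other related results}
For $d\ge N^\tau$, bulk eigenvectors are Gaussian by \cite{BHY,MY}. Optimal delocalization in the bulk for $d\gtrsim(\log N)^2$ is proved in \cite{HK1}. In \cite{BCHHK}, the mass on large coordinates is shown to vanish on average over the bulk whenever $d\to\infty$. For random regular graphs, almost eigenvectors are Gaussian waves with a variance in $[0,1]$ \cite{BS}, and at the edge the variance is one \cite{HHY}. Treating Gaussianity and loss of mass as separate questions goes back to these two papers. Corollary \ref{cor} shows that for Erd\H os--R\'enyi graphs every variance in $(0,1]$ occurs.

Several other ideas are borrowed. The role of the degree in the self-energy is from \cite{ADK1,ADK2}, that of the second sphere is from \cite{ADK3}, and the divergence of the localization length is studied in \cite{ADK4}. Section \ref{s3} is in the spirit of the deletion method \cite{JR} and of random restriction \cite{BT}. Replacing entries in a free energy follows \cite{Cha}; see also \cite{DMS}. Random relabelling is used as in \cite{BKY,HK2}.

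\subsection*{Organization}
Section \ref{s2} contains two a priori estimates. Theorem \ref{flat} is proved in Section \ref{s3}, and Theorem \ref{all}(ii) is deduced from it in Section \ref{s4}. Sections \ref{s5} and \ref{s6} treat the critical window and prove the remaining results.

\subsection*{Conventions}
The number $N$ is large, and $c,C$ are positive constants that may depend on fixed parameters. ``With high probability'' means with probability $1-o(1)$, and $o_\P(1)$ denotes a quantity tending to zero in probability. For the inequalities of Hoeffding, Azuma, Bernstein, Bennett and Efron--Stein, and for symmetrization, contraction and Gaussian and convex concentration, see \cite{BLM}.

\section{Preliminaries}\label{s2}

We have $|H_{xy}|\le d^{-1/2}$, and $\E H_{xy}^2=1/N$ for $x\ne y$. Since $d\ge2\log N$, \cite[Corollary 3.12 and Remark 3.13]{BvH} give an absolute constant $K\ge3$ with
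\begin{equation}\label{norm}
\P(\|H\|>K)\le N^{-2}.
\end{equation}
When $\|H\|\le K$, we have $\lambda_2,\dots,\lambda_N\in[-K,K]$, and
\begin{equation}\label{mean}
f|\langle\e,\phi\rangle|\le2K\|\phi\|+\|(A-\lambda)\phi\|\qquad(|\lambda|\le K).
\end{equation}

For $z=E+\ii\eta$, let $G=(A-z)^{-1}$, and let $m$ be the Stieltjes transform of the semicircle law, so that $z+m=-1/m$ and $|m|\le1$. Let $A^{(S)}$ be the minor with the vertices of $S$ removed, and $G^{(S)}$ its Green function padded with zeros. The matrix $G-G^{(S)}$ has rank at most $|S|$ and norm at most $2/\eta$. Hence its trace norm and Hilbert--Schmidt norm satisfy
\begin{equation}\label{rank}
\|G-G^{(S)}\|_{\rm tr}\le2|S|/\eta,\qquad\|G-G^{(S)}\|_{\rm HS}\le2|S|^{1/2}/\eta .
\end{equation}
We use the Efron--Stein inequality in the form $\var Z\le\sum_x\E|Z-Z^{(x)}|^2$, where $Z^{(x)}$ does not depend on row $x$. For instance, $\var(N^{-1}\tr G)\le4/(N\eta^2)$.

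\begin{lemma}\label{small}
For every $\eps>0$ there is $\delta_1>0$ such that, with probability $1-O(N^{-1})$, for all $U$ with $|U|\le\delta_1N$ and all $a,a'\in[-1,1]^U$,
\[
\sum_{x,y\in U}H_{xy}^2\le\eps|U|,\qquad|\langle a,Ha'\rangle|\le\eps|U|.
\]
\end{lemma}
\begin{proof}
We may take $a,a'$ to be sign vectors. Let $|U|=n=\rho N$. Both quantities are sums of independent terms of size $o(1)$, with mean and variance $O(\rho n)$. Bennett's inequality bounds the probability of failure by $(C_\eps\rho)^{4n}$. There are at most $(4e/\rho)^n$ choices of $U,a,a'$, and we sum over $n$.
\end{proof}

The next law is weak, but it holds at the edge even if some vertices have large degree.

\begin{lemma}\label{weak}
For every $\eps\in(0,1)$ there are $c,C>0$ such that, for $|E|\le K+2$ and $0<\eta\le1$,
\[
\E\big(|G_{11}-m|-\eps\big)_+\le CN^{-c}\eta^{-C}.
\]
\end{lemma}
\begin{proof}
Since $A-H$ has rank one and the vertices are exchangeable, we may replace $A$ by $H$. Put $g=\E G_{11}$ and $\mathcal E(\eta)=\E(|G_{11}|-4)_+$, and fix $\eps_1\ll\eps^2$. By Schur's formula,
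\[
-1/G_{11}=z+g+\sum_y(H_{1y}^2-N^{-1})G^{(1)}_{yy}
\]
up to an error with $L^2$ norm $O(N^{-1/2}\eta^{-1})$. Split $G^{(1)}_{yy}$ into a part of modulus at most $4$ and a part of modulus $(|G^{(1)}_{yy}|-4)_+$. Bernstein's inequality for the first part, and Markov's inequality and \eqref{rank} for the second, give
\[
\P\big(|1/G_{11}+z+g|>\eps_1\big)\le\Pi(\eta):=C\big(\mathcal E(\eta)+N^{-c}/\eta\big).
\]

Suppose that $\mathcal E,\Pi\le\eps_1$ on $[\eta,1]$. With positive probability the event above fails and $|G_{11}|\le5$, so $|z+g|\ge1/6$. Taking expectations gives $g=-1/(z+g)+O(\eps_1)$, that is, $(g-m)(g-1/m)=O(\eps_1)$. At height $1$ we have $\im(g-1/m)\ge1$, and $|m-1/m|=|z^2-4|^{1/2}$ increases with the height. By continuity, $g-m=O(\sqrt{\eps_1})$ on $[\eta,1]$. Hence $\P(|G_{11}-m|>\eps)\le\Pi$ there, and
\begin{equation}\label{w1}
\E(|G_{11}-m|-\eps)_+\le5\Pi+\mathcal E.
\end{equation}
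Since $|\partial_\eta G_{11}|\le|G_{11}|/\eta$, halving $\eta$ at most doubles $|G_{11}|$. Thus \eqref{w1} yields $\mathcal E(\eta'/2)\le C(\mathcal E(\eta')+N^{-c}/\eta')$ for $\eta'\in[\eta,1]$.

As $\mathcal E=0$ on $[1/4,1]$, induction gives $\mathcal E(\eta)\le N^{-c}\eta^{-C}$ and \eqref{w1}, as long as $N^{-c}\eta^{-C}$ is below a small constant. For smaller $\eta$ the claim follows from $|G_{11}|\le1/\eta$.
\end{proof}

\section{Proof of Theorem \ref{flat}}\label{s3}

We shall apply Schur's formula to the set $S$ of the largest coordinates of $\phi$. Write $s=|S|$ and $\delta=s/N$. Since $S$ depends on the graph, we need estimates that fail with probability $\delta^{Ds}$ for a large constant $D$. Such estimates become true after $O(s)$ rows have been deleted.

\subsection{Large deviations after deletion}
In the next two lemmas $D$ is fixed, $\delta\le\delta_0$ for a sufficiently small constant $\delta_0$, and $y$ ranges over a set with between $3N/4$ and $N$ elements. We call a set $F$ \emph{admissible} if $|F|\le s\log(1/\delta)$.

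\begin{lemma}\label{quad}
Let $(X_y,X_y')$ be i.i.d.\ centered real pairs with $\E X_y^2,\E X_y'^2\le\delta$. Let $Q$ be a complex symmetric matrix with zero diagonal and $\|Q\|\le1$. Outside an event of probability $\delta^{Ds}$, if $\|X\|,\|X'\|\le K\sqrt s$, then there are sets $F_1,F_2$ of size at most $C_Ds$ such that

(i) $|X_{F^c}^TQX'|\le\delta^{1/25}s$ for every admissible $F\supset F_1$;

(ii) $|X_{F_2^c}^TQX_{F_2^c}|\le\delta^{1/25}s$.
\end{lemma}
\begin{proof}
Let $\omega=\delta^{1/10}$ and $Y=\{y:|X_y|\vee|X'_y|>\omega\}$. As $\E|Y|\le2s/\omega^2$, we have $n:=|Y|\le4s/\omega^2$ except with probability $e^{-cs/\omega^2}$.

\emph{The large entries.} Given $n$, reveal the points $y_1,\dots,y_n$ of $Y$ in uniformly random order, together with their values. Given the past, $y_j$ is uniform on at least $N/2$ indices. Let $\xi_j$ be a vector determined by the past. Call step $j$ bad if $\|\xi_j\|\le K\sqrt s$ and $|(Q\xi_j)(y_j)|>\omega^2$. This has conditional probability at most $2K^2\delta\omega^{-4}$. For $l\ge s$, the probability of $l$ bad steps is therefore at most
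\[
\binom nl(2K^2\delta\omega^{-4})^l\le(C\delta\omega^{-6})^l\le\delta^{l/3}.
\]

We use this three times. First let $\xi_j$ be the restriction of $X'$ to $\{y_1,\dots,y_{j-1}\}$, and then do the same in the reverse order. Let $F_1$ collect the bad points of these two runs. In the third run, let $\xi_j$ be the restriction of $X$ to the earlier points that were not bad in this run, and let $F_2$ collect its bad points. Since $Q$ has zero diagonal and $\sum_{y\in Y}|X_y|\le2Ks/\omega$, we obtain
\[
|X_{Y\setminus F}^TQX'_Y|\le4K\omega s\quad(F\supset F_1),\qquad|X_{Y\setminus F_2}^TQX_{Y\setminus F_2}|\le4K\omega s.
\]

\emph{The small entries.} Condition on everything revealed so far. The pairs outside $Y$ are independent and bounded by $\omega$, with means $O(\delta/\omega)$ and variances at most $2\delta$. Let $Z,Z'$ be their centered versions, extended by zero on $Y$. For admissible $F$ we have $X_{F^c}=X_{Y\setminus F}+Z$ and $X'=X'_Y+Z'$, up to errors of norm $O(\sqrt{\omega s})$.

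By Hoeffding's inequality, each of $Z^TQX_Y'$, $X_{Y\setminus F}^TQZ'$ and $X_{Y\setminus F}^TQZ$ is $O(\sqrt\omega s)$ except with probability $4e^{-cs/\omega}$. This survives a union bound over the at most $\exp(2s\log^2\delta)$ admissible sets.

The same bound holds for $Z^TQZ$ and $Z^TQZ'$. By polarization it suffices to treat $Z^TQZ$ with $Q$ real. This equals $\|(I+Q)^{1/2}Z\|^2-\|Z\|^2$, and the two terms have the same expectation, which is $O(s)$. By Talagrand's convex concentration inequality, each norm is within $\sqrt{\omega s}$ of its root mean square except with probability $Ce^{-cs/\omega}$. Finally, $C\sqrt\omega\le\delta^{1/25}$.
\end{proof}

\begin{lemma}\label{lin}
Let $\omega=\delta^{c}$ with $c>0$ fixed, and let $Z_y$ be independent. Assume either that $\sum\E|Z_y|\le\omega^3s$, or that the $Z_y$ are centered and $\sum\E|Z_y|^2\le\omega^3s$. Outside an event of probability $\delta^{Ds}$, the set $F_3=\{y:|Z_y|>\omega\}$ has size $O(s)$, and $|\sum_{y\notin F}Z_y|\le2\sqrt\omega s$ for every admissible $F\supset F_3$.
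\end{lemma}
\begin{proof}
We have $\E|F_3|\le\omega s$, so $\P(|F_3|\ge l)\le\omega^l$ for $l\ge3s$. The sum over $y\notin F_3$ has mean $O(\omega^2s)$ and variance at most $\omega^3s$. By Bernstein's inequality, its modulus exceeds $\sqrt\omega s$ with probability at most $4e^{-cs/\sqrt\omega}$. Each further deletion changes it by at most $\omega$.
\end{proof}

Let $\eps=\kappa/(32K^2)$, and let $\gamma\le\kappa/100$ be a sufficiently small constant. For a set $S$, put $B=H_{S^cS}$, let $\eta$ be the power of two in $[\delta^{2\gamma},2\delta^{2\gamma})$, and let $\mathbf D_s=\{E+\ii\eta:E\in\eta\mathbb Z,\ |E|\le K+1\}$.

\begin{proposition}\label{block}
With probability $1-O(N^{-c})$ the following holds. For all $S$ with $1\le s\le\delta_0N$, all $z\in\mathbf D_s$, all $a\in\{\pm1\}^S$ and all $b\in\R^S$ with $\|b\|^2\le s$, there is $F\subset S^c$ with $|F|\le Cs$ such that $\xi=(Ba)_{F^c}$ satisfies
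\begin{equation}\label{eqblock}
\Big|\xi^TG^{(S)}Bb-m\sum_{x\in S}a_xb_x\sum_{y\notin S\cup F}H_{xy}^2\Big|\le\eps K^2\|b\|_1+\delta^cs,\qquad\|G^{(S)}\xi\|^2\le Cs/\eta .
\end{equation}
\end{proposition}
\begin{proof}
Let $m_y$ be the point nearest to $G^{(S)}_{yy}$ in the closed disc of radius $\eps$ around $m$. Apply Lemma \ref{weak} and Markov's inequality at the $O(N^{2\gamma})$ points of $\bigcup_s\mathbf D_s$, and use \eqref{rank}. With probability $1-O(N^{-c})$ we get
\begin{equation}\label{minor}
\frac1N\sum_{y\notin S}|G_{yy}^{(S)}-m_y|\le N^{-c}+2\delta/\eta\le\delta^{c/2}
\end{equation}
for all $S$ and $z$. By \eqref{norm} we may also discard the event $\|H\|>K$.

It suffices to take $b$ in a net of mesh $\delta\sqrt s$. For each $s$ there are then at most $\delta^{-4s}$ choices of $(S,z,a,b)$. So it is enough to bound the failure probability by $O(\delta^{10s})$ for one choice, conditionally on a minor satisfying \eqref{minor}.

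Let $X=Ba$ and $X'=Bb$, and let $Q$ be $\eta/2$ times the off-diagonal part of $G^{(S)}$. Apply Lemma \ref{quad}(i), and apply Lemma \ref{lin} to the two families
\[
m_y\sum_{x\ne x'}B_{yx}B_{yx'}a_xb_{x'}\qquad\text{and}\qquad|G^{(S)}_{yy}-m_y|(X_y^2+X_y'^2).
\]
The first is centered with total variance $O(\delta s)$. The second has total expectation at most $2\delta^{c/2}s$. Let $F_0$ be the union of the three deleted sets, so that $|F_0|\le C_1s$.

There are at most $(e/\delta)^{C_1s}$ possible values of $F_0$. With a larger $D$, Lemma \ref{quad}(ii) therefore holds simultaneously for all matrices obtained from $Q$ by erasing the rows and columns in such a set. Let $F=F_0\cup F_2$, where $F_2$ corresponds to the actual $F_0$.

The off-diagonal parts of $\xi^TG^{(S)}X'$ and $\xi^TG^{(S)}\xi$ are now at most $2\delta^{1/25}s/\eta$. Up to errors $\delta^cs$, their diagonal parts are $\sum_{y\notin F}m_y\sum_xB_{yx}^2a_xb_x$ and $\sum_{y\notin F}m_yX_y^2=O(s)$. The claim follows from $\sum_yH_{xy}^2\le K^2$ and $\|G^{(S)}\xi\|^2=\eta^{-1}\im\xi^TG^{(S)}\xi$.
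\end{proof}

\subsection{The extremal scale}
Let $\phi_1^*\ge\phi_2^*\ge\cdots$ be the moduli of the entries of $\phi\neq0$. Choose $s$ to maximize $s^{1/2-\gamma}\phi_s^*$. Let $S$ carry the $s$ largest entries, and put $t=\phi_s^*$. It suffices to prove that
\begin{equation}\label{goal}
t\sqrt s\le C\delta^\gamma,
\end{equation}
for then $\phi_j^*\le Cj^{-1/2}(j/N)^\gamma$ for all $j$, which gives \eqref{eqflat}. The bound \eqref{goal} is immediate if $\delta>\delta_0$ or $|S\cap\V_\kappa|\ge s/2$, so we assume neither.

By the choice of $s$, we have $\phi_j^*\le t(s/j)^{1/2-\gamma}$ for all $j$. Hence
\begin{equation}\label{extremal}
\|\phi_S\|_1\le2st,\qquad\|\phi_U\|\le t\sqrt{s/(2\gamma)}\,(|U|/s)^\gamma\quad\text{for all }U.
\end{equation}
Choose $z\in\mathbf D_s$ with $|E-\lambda|\le\eta$, so that $r=(A-z)\phi$ has norm $O(\eta)$. Let $\beta_x=\sum_yH_{xy}^2$. For $x\notin\V_\kappa$ we have $|\beta_x-1|\le|D_x/d-1|+O(1/d)\le1-\kappa/2$, and so
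\[
|z+\beta_xm|=|(\beta_x-1)m-1/m|\ge\kappa/2 .
\]
Aligning signs with either the real or the imaginary parts, we find $a\in\{\pm1\}^S$ such that
\begin{equation}\label{lower}
\Big|\sum_{x\in S}a_x\phi(x)(z+\beta_xm)\Big|\ge\kappa st/8 .
\end{equation}

Apply Proposition \ref{block} with $b=\sqrt{2\gamma}\,\phi_S/t$, and let $U=S\cup F$. The two blocks of the equation $(A-z)\phi=r$ read
\[
z\phi_S=H_{SS}\phi_S+B^T\phi_{S^c}+f\langle\e,\phi\rangle\e_S-r_S,\qquad
\phi_{S^c}=G^{(S)}\big(r_{S^c}-B\phi_S-f\langle\e_S,\phi\rangle\e_{S^c}\big).
\]
Here $f\langle\e,\phi\rangle=O(1)$ by \eqref{mean}, and $\langle\e_S,\phi\rangle=O(\sqrt\delta)$. Also $\|fG^{(S)}\e_{S^c}\|=O(1/\eta)$, as one sees by expanding $G^{(S)}(A^{(S)}-z)\e_{S^c}=\e_{S^c}$. Pair the first equation with $a$, and substitute the second into $\langle\xi,\phi_{S^c}\rangle$. With the second bound of \eqref{eqblock}, this gives
\begin{equation}\label{tested}
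z\langle a,\phi_S\rangle+\xi^TG^{(S)}B\phi_S=\langle a,H\phi_U\rangle+O(\sqrt{\eta s}).
\end{equation}

For $L\ge1$, at most $s/L^2$ entries of $\phi$ exceed $Lt$ in modulus. Lemma \ref{small} with a parameter $\eps'$, together with \eqref{extremal}, therefore gives
\[
|\langle a,H\phi_U\rangle|+\sum_{x\in S}|\phi(x)|\sum_{y\in U}H_{xy}^2\le C\big(L\eps'+L^{-2\gamma}+\sqrt{\eps'}\big)st .
\]
Choose $L$ large, then $\eps'$ small, and then decrease $\delta_0$. By \eqref{eqblock} and \eqref{tested}, the left side of \eqref{lower} is at most $2\eps K^2st+\kappa st/32+C\sqrt{\eta s}$. Hence $\kappa st/32\le C\sqrt{\eta s}$, which is \eqref{goal}. This proves Theorem \ref{flat}.

\section{Applications of Theorem \ref{flat}}\label{s4}

\subsection{Flat approximate eigenvectors are Gaussian}
For $X\in\R^{N\times k}$, let $\|X\|_N^2=N^{-1}\sum X_{xa}^2$ and $\|X\|_1=\sum|X_{xa}|$. Let $\W(X)$ be the quadratic Wasserstein distance between the empirical law of the rows of $X$ and $\mathcal N(0,I_k)$. It is $1$-Lipschitz for $\|\cdot\|_N$. By \cite[Theorem 1]{FG}, a standard Gaussian matrix $Z$ satisfies $\E\W(Z)^2\le N^{-c_k}$ for some $c_k>0$. Below, $\Lambda$ is a real diagonal $k\times k$ matrix, $\mu\in\R^k$, and $\1=\sqrt N\e$.

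\begin{proposition}\label{gauss}
Fix $k$, $C_1>0$ and $\gamma\in(0,1/2]$. There is $c>0$ such that, for every $\zeta\in[d^{-c},c]$, the following holds with probability $1-O(N^{-1/2})$. If $\|\Lambda\|,\|\mu\|\le C_1$, if
\begin{equation}\label{hyp}
\|N^{-1}X^TX-I\|\le\zeta,\quad\|N^{-1}X^T\1\|\le\zeta,\quad\|X_U\|_N\le\zeta+C_1(|U|/N)^\gamma\ \text{ for all }U,
\end{equation}
and if $\|HX-X\Lambda-\1\mu^T\|_1\le\zeta N$, then $\W(X)\le2\zeta^{\gamma/25}$.
\end{proposition}

We begin with a GOE matrix $W$ of off-diagonal variance $1/N$.

\begin{lemma}\label{goe}
There is $c>0$ such that, for $\rho\in[N^{-c},c]$, the following holds with high probability. We have $\W(X)\le\rho^{1/5}$ whenever there are $\Lambda,\mu,U$ for which all of
\[
|U|/N,\quad\|N^{-1}X^TX-I\|,\quad\|N^{-1}X^T\1\|,\quad\|X_U\|_N,\quad\|(WX-X\Lambda-\1\mu^T)_{U^c}\|_N
\]
are at most $\rho$.
\end{lemma}
\begin{proof}
With high probability, $\|W\|\le3$ and every interval of length $2\sqrt\rho$ contains $O(\sqrt\rho N)$ eigenvalues of $W$ \cite{EYY}. Let $P$ project onto the space of vectors that vanish on $U$ and are orthogonal to $\e$. The compression of $W$ to this space is a GOE matrix, so its eigenvector matrix $O$ is Haar distributed. By interlacing it obeys the same counting bound.

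We have $\|X-PX\|_N+\|PWPX-PX\Lambda\|_N=O(\rho)$. Project the $a$th column of $PX$ onto the eigenvalues within $\sqrt\rho$ of $\Lambda_{aa}$, and orthonormalize the results. This gives $\|X-\sqrt NOY\|_N=O(\sqrt\rho)$, where $Y$ is an orthonormal $k$-frame with $O(\sqrt\rho N)$ nonzero rows. Taking $Y$ in a $\rho$-net leaves $\exp(CN\sqrt\rho\log(1/\rho))$ pairs $(U,Y)$.

For a fixed pair, $OY$ has the law of $PZ(Z^TPZ)^{-1/2}$. Gaussian concentration for $\W(Z)$, for $\|Z-PZ\|_N$ and for the singular values of $PZ$ gives $\P(\W(\sqrt NOY)>\rho^{1/5}/2)\le Ce^{-cN\rho^{2/5}}$. A union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gauss}]
Let $L=d^{1/16}$ and $\rho=\zeta^{\gamma/5}$. We may assume that $\zeta\ge L^{-2\gamma}$. Round all entries of $X,\Lambda,\mu$ to the grid $L^{-1}\mathbb Z\cap[-L,L]$. By \eqref{hyp}, this moves $X$ by $O(\zeta)$. If $\|H\|\le K$, then \eqref{hyp} and the residual bound persist with $C\zeta$ in place of $\zeta$.

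Let $\mathcal X$ be the deterministic set of grid triples that satisfy this weakened form of \eqref{hyp} and have $\W(X)>\rho^{1/5}$. We may assume that it is nonempty. Put
\[
\mathcal F(M)=\min_{\mathcal X}N^{-1}\|MX-X\Lambda-\1\mu^T\|_1 .
\]
It suffices to show that $\mathcal F(H)\ge\sqrt\zeta/4$ with the stated probability.

Suppose that $\mathcal F(W)\le\sqrt\zeta$. Then Lemma \ref{goe} applies to a minimizer, with $U$ the set of rows on which the residual has $\ell^1$ norm above $\zeta^{1/4}$. With high probability this is a contradiction, so $\E\mathcal F(W)\ge\sqrt\zeta/2$.

Let $\varphi(t)=(t^2+L^{-2})^{1/2}$ and
\[
\widetilde{\mathcal F}(M)=-\frac1{L^2N}\log\sum_{\mathcal X}\exp\Big(-L^2\sum_{x,a}\varphi\big((MX-X\Lambda-\1\mu^T)_{xa}\big)\Big).
\]
Since $\log|\mathcal X|\le CN\log L$, we have $|\widetilde{\mathcal F}-\mathcal F|\le C/L$. For $j\le3$, the $j$th derivative of the exponent in one entry of $M$ is $O(L^{2j+1})$, so that of $\widetilde{\mathcal F}$ is $O(L^{3j-2}/N)$. The off-diagonal entries of $H$ and $W$ have equal first two moments, and third absolute moments $O(N^{-1}d^{-1/2})$. Replacing the entries one at a time gives
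\[
|\E\widetilde{\mathcal F}(H)-\E\widetilde{\mathcal F}(W)|\le CL^7d^{-1/2}+CL^4/N\le C/L .
\]
Finally, $\mathcal F$ is $O(L/N)$-Lipschitz in each entry, so $\var\mathcal F(H)\le CL^2/N$. Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{all}(ii)}\label{s42}
Chernoff's bound reads $\P(|D_x-d|\ge td)\le C\exp(-d((1+t)\log(1+t)-t))$ for $t\le1$, and the rate at $t=1$ is $1/b_*$. So for small $\kappa$, the set $\V_\kappa$ is empty with probability $1-O(N^{-c})$. Let $X=\sqrt N(u_{i_1},\dots,u_{i_k})$. Theorem \ref{flat}, \eqref{mean} and Proposition \ref{gauss}, with $\mu_a=-f\langle\e,u_{i_a}\rangle$, give $\E\W(X)^2=O(d^{-c})$.

Take $Z$ independent of $X$, and let $\pi_0$ be a permutation of the rows with $\|X-\pi_0Z\|_N\le\W(X)+\W(Z)$. Let $\pi$ be an independent uniform permutation. Then $\pi X$ has the law of $X$, and $\pi\pi_0Z$ has the law of $Z$. This is the required coupling, because
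\begin{equation}\label{relabel}
\E\langle v,\pi y\rangle^2\le\|y\|^2/(N-1)\qquad(v\in\mathbb S_\perp,\ y\in\R^N).
\end{equation}

\section{Proof of Theorem \ref{profile}}\label{s5}

For $d\ge3\log N$, all our claims follow from Section \ref{s42}. Passing to a subsequence, we assume from now on that $d\le3\log N$ and $\theta\to\theta_\infty\in[0,\infty)$. If $\theta_\infty=0$ we allow arbitrary indices, as in Theorem \ref{all}(i).

Fix a small $\eps\le1/20$, with $\eps\ll\theta_\infty$ if $\theta_\infty>0$. Then fix a sufficiently small $\nu>0$, and let $\kappa=\nu/100$. Unless stated otherwise, $z=E+\ii\eta$ with $|E|\le K+1$ and $\eta=N^{-\nu}$.

An event is \emph{negligible} if its probability is $O(N^{-c})$, where $c>0$ does not depend on $\nu$ once $\nu$ is small. A variable is negligible if it is $O(N^{-c})$ outside such an event, and $X\approx Y$ means that $\|X-Y\|$ is negligible. Factors $(d/\eta)^{O(1)}$ are absorbed by this notation. In particular, we may take expectations of negligible variables whose moments are bounded by such factors.

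Recall that $R=\log N/\log d$, and define
\[
g=\E G_{11},\qquad w=-\frac1{z+g},\qquad T=\frac{\im g}\eta=\E\|G\e_1\|^2,\qquad\Theta=R\big(|w|^{-2}-1\big),
\]
where $\e_x$ is the $x$th coordinate vector. By Lemma \ref{weak} we have $|g-m|\le1/10$, $c\le|w|\le10/9$ and $T\ge c$. Also $|G_{11}|\le1.1$ outside a negligible event. The number $|w|^2$ is the factor by which the mass of a wave changes from one sphere to the next. As $R/d\to0$, we need to control each step only up to a relative error $O(1/d)$.

\subsection{The diagonal of the Green function}
Let $h$ be a vector of at most $N$ independent copies of $H_{12}$, and let $|m_y|\le2$ be deterministic. Set
\begin{equation}\label{Gamma}
\sigma=d^{-1/2}\sum_yh_ym_y,\qquad\Gamma=-\frac1{z+g+\sigma\1(|\sigma|\le1/2)}=w+w^2\sigma+O(|\sigma|^2).
\end{equation}
Then $|\Gamma-w|\le C|\sigma|$, and $\sqrt d(\Gamma-w)$ is subgaussian by Bernstein's inequality. Let $\Xi,\Xi'$ be linear forms in $h$ with second moments at most $\tau^2$. Expanding the products gives
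\begin{equation}\label{mom}
\E|\sigma|^2\le C/d,\qquad|\E\sigma\Xi\Xi'|+\E|\sigma|^2|\Xi|^2\le C\tau^2/d .
\end{equation}
Consequently,
\begin{equation}\label{mom2}
\E\Gamma=w+O(1/d),\quad\E|\Gamma|^2=|w|^2+O(1/d),\quad\E|\Gamma\Xi|^2=\big(|w|^2+O(1/d)\big)\E|\Xi|^2 .
\end{equation}

Given $D_x\le3d$, the neighbours of $x$ form a uniform subset independent of $A^{(x)}$. The off-diagonal terms in Schur's formula are then negligible, so
\begin{equation}\label{schur}
-1/G_{xx}\approx z+\frac1d\sum_{y\sim x}G_{yy}^{(x)} .
\end{equation}
Take $h=(H_{1y})_{y\ne1}$, and let $m_y$ be $G^{(1)}_{yy}$ truncated at modulus $2$. Lemma \ref{weak} and the concentration of the trace give
\begin{equation}\label{column}
G_{11}\approx\Gamma,\qquad G\e_1\approx\Gamma\,(\e_1-G^{(1)}h).
\end{equation}

\begin{lemma}\label{diag}
(i) We have $g=w+O(1/d)$ and $\Theta=R/T+O(R/d)$. In particular, $|w|\le1+C/d$.

(ii) Outside a negligible event, $\|G\e_1\|^2\le CT$ with an absolute constant $C$.

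(iii) Let $J_x=d^{-1}\sum_{y\sim x}(D_y-1-d)$. Conditionally on any value of $D_x\le3d$, we have $\P(|J_x|>t)\le Ce^{-4t}+O(N^{-c})$, and outside a negligible event
\begin{equation}\label{self}
\frac1{wG_{xx}}=w^{-2}-1-\frac{D_x-2d+w^2J_x}d+O(1/d).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{column}, \eqref{mom2} and \eqref{rank}, we have $g=w+O(1/d)$ and $T=(|w|^2+O(1/d))(1+T)$. This is (i).

Next consider the empirical law of the pairs $(G_{yy},D_y\wedge3d)$. By Efron--Stein and \eqref{rank}, the integral of a $1$-Lipschitz function against it has variance $O((d+1/\eta)^2/N)$. A partition of unity of mesh $N^{-1/20}$ shows that its $1$-Wasserstein distance from its mean is negligible. The same holds after removing a vertex. Sampling at most $3d$ vertices with or without replacement differs by a negligible event. So \eqref{schur} gives a coupling under which
\begin{equation}\label{rde}
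-1/G_{xx}\approx z+\frac1d\sum_{i\le D_x}\Gamma_i,\qquad J_x\approx\frac1d\sum_{i\le D_x}(\Delta_i-d),
\end{equation}
where the $(\Gamma_i,\Delta_i)$ are i.i.d.\ copies of $(G_{11},D_1)$, independent of $D_x$. The binomial moment generating function now gives the tail bound for $J_x$.

For (ii), let $t=\im G_{11}/\eta=\|G\e_1\|^2$ and $q(M)=\E t\1(t>M)$. The imaginary part of \eqref{rde} shows that $t\le2(1+d^{-1}\sum_{i\le3d}t_i)$ outside a negligible event, where the $t_i$ are i.i.d.\ copies of $t$. Let $M\ge CT$. Apply Hoeffding's inequality to the terms with $t_i\le2M$ and Markov's inequality to the others. This gives $\P(t>M)\le N^{-c}+Cq(2M)/M$, and hence
\[
q(M)\le Cq(2M)+2MN^{-c}.
\]
Since $q$ vanishes beyond $\eta^{-2}$, iteration yields $q(CT)\le\eta^{-C}N^{-c}$.

For \eqref{self}, first use \eqref{rde} at the vertex $1$. By \eqref{column}, we may assume that $\sqrt d(\Gamma_i-w)$ is subgaussian with mean $O(d^{-1/2})$. On the event $D_1\le3d$ we then have
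\[
\frac1d\sum_{i\le D_1}\Gamma_i-g=w\,\frac{D_1-d}d+Y,
\]
where $dY$ and $(D_1-d)/\sqrt d$ are subgaussian. Taylor expansion gives $G_{11}\approx w+w^3(D_1-d)/d+Y'$ with $\E e^{cd|Y'|}\le2$. Insert this expansion for each $\Gamma_i$ in \eqref{rde} at the vertex $x$. As $\P(\sum_{i\le3d}|Y_i'|>C)\le e^{-d}$, we obtain
\[
-1/G_{xx}=z+wD_x/d+w^3J_x/d+O(1/d).
\]
It remains to use $z=-1/w-w+O(1/d)$.
\end{proof}

\subsection{The vertices of large degree}
Let $\V=\V_\kappa$ and $\ell=\sqrt{\log d}$, and put
\[
D_*=(2+\theta/R)d,\qquad\cS=\{x:D_x\ge D_*-\tfrac12\log d\}.
\]
Stirling's formula and convexity give $\P(D_x=n)\le Cd^{-1/2}e^{-d/b_*}2^{2d-n}$ for $d\le n\le3d$. By the definition of $\theta$, this implies
\begin{equation}\label{degree}
N\,\P(D_x=n)\le C\,2^{D_*-n}.
\end{equation}
When $\theta>0$ and $n=2d+O(\log d)$, there is a matching lower bound. With high probability all degrees lie in $[\kappa d,3d]$.

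Suppose that $\theta_\infty>0$. The function $E\mapsto\Theta(E+\ii\eta)$ is continuous, is $o(1)$ at $0$, and is at least $R$ at $K+1$. Let $E_*$ be the largest $E\in[0,K+1]$ at which it equals $\theta-\eps$. By Lemma \ref{diag}(i) and continuity,
\begin{equation}\label{outside}
\Theta\ge\theta-\eps,\quad T\le CR,\quad\im w=O(R\eta),\quad\re w<0\qquad(E_*\le E\le K+1).
\end{equation}
If $\theta_\infty=0$, put $E_*=0$. In this case $\Theta\ge\theta-\eps$ for all $E$. Let $\mathbf D$ be the set of the $O(N^\nu)$ points $E+\ii\eta$ with $E\in E_*+\eta\mathbb Z$ and $|E|\le K+1$.

\begin{lemma}\label{hubs}
The following statements hold with high probability.

(i) We have $|\V|\le N^{4\kappa}$ and $|\cS|\le\sqrt d$. Each $x\in\V$ satisfies $d\le D_x\le D_*+\ell$ and $|J_x|\le\ell+(D_*-D_x)_+/4$.

(ii) For all $z\in\mathbf D$, \eqref{self} holds at every $x\in\V$. Distinct $x,x'\in\V$ are not adjacent and satisfy $|G_{xx'}|\le N^{-1/4}$.

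(iii) If $\theta_\infty>0$, then $\lambda_{k+1}>E_*$.
\end{lemma}
\begin{proof}
By \eqref{degree}, $\E|\V|\le N^{3\kappa}$ and $\E|\cS|\le Cd^{0.35}$. Part (i) and the first claim of (ii) follow from \eqref{degree}, Lemma \ref{diag}(iii) and a union bound.

Condition on $A^{(x)}$, which determines $D_{x'}$ up to $1$, and on $D_x\le3d$. Then $x\sim x'$ has probability $O(d/N)$, and $G_{xx'}=-G_{xx}\sum_yA_{xy}G^{(x)}_{yx'}$ has expected modulus $O(d\eta^{-2}N^{-1/2})$. A union bound over pairs and over $\mathbf D$ completes (ii).

For (iii), the number of vertices with $D_x\ge D_*-\ell$ has expectation of order $2^\ell$. Two degrees share only one edge variable, so Chebyshev's inequality shows that there are at least $k+1$ such vertices. At $z=E_*+\ii\eta$ we have $w=-1+o(1)$, and \eqref{self} gives $1/G_{xx}=(1+o(1))\eps/R$ for each of them. By (ii), $\re G$ has a positive definite principal block of size $k+1$. The number of positive eigenvalues of $\re G$ equals the number of eigenvalues of $A$ above $E_*$.
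\end{proof}

Let $(\lambda,u)$ be one of the eigenpairs under consideration. By Lemma \ref{hubs}(iii), we can choose $z\in\mathbf D$ with $|E-\lambda|\le\eta$ and $\Theta(z)\ge\theta-\eps$, and with $E\ge E_*$ if $\theta_\infty>0$. Define
\begin{equation}\label{Psi}
\Psi=u_\cS-G^{(\cS)}Au_\cS\quad\text{if }\Theta(z)\le\theta+\eps,\qquad\Psi=0\quad\text{otherwise}.
\end{equation}

\begin{lemma}\label{decomp}
With high probability, for all these eigenpairs we have $\|u-\Psi\|\le2$, and $u^\flat:=u-\re\Psi$ satisfies $\|(A-\lambda)u^\flat\|\le\eta^{1/3}$ and \eqref{eqflat}.
\end{lemma}
\begin{proof}
For $x\in\V$, Lemma \ref{hubs} gives $|1/G_{xx}|\le C$ and
\[
\frac d{|wG_{xx}|}\ge\frac dR(\Theta-\theta)+\frac12(D_*-D_x)_+-4\ell .
\]
Since $2\log d\le d/R\le3\log d$, we get $|G_{xx}|\le d$ on $\V\setminus\cS$, and on all of $\V$ if $\Theta>\theta+\eps$. Moreover, $u(x)^2\le2\eta|G_{xx}|$. So if $\Theta>\theta+\eps$, Theorem \ref{flat} applies to $u$ itself.

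Otherwise, the eigenvalue equation gives $u-\Psi=(\lambda-z)G^{(\cS)}u$, which has norm at most $2$ and vanishes on $\cS$. We also have $\Psi=Gy$ with $y=(G_{\cS\cS})^{-1}u_\cS$. By Lemma \ref{hubs}(ii) and $|u(x)/G_{xx}|\le C\sqrt\eta$, we get $\|(A-z)\Psi\|=\|y\|\le Cd\sqrt\eta$, and $|\Psi(x)|\le N^{-1/5}$ on $\V\setminus\cS$. Theorem \ref{flat} therefore applies to $u^\flat$.
\end{proof}

\subsection{There are no flat outliers}

\begin{proposition}\label{noflat}
Suppose that $\theta_\infty>0$. With high probability, every $\phi\in\R^N$ that satisfies \eqref{eqflat} and $\|(A-\lambda)\phi\|\le\eta^{1/3}$ for some $\lambda\in[E_*,K]$ has $\|\phi\|^2\le CR/d$.
\end{proposition}
\begin{proof}
We evaluate $\phi$ on a random sample of vertices, and show that its mean square there is smaller by a factor $|w|^2$. In this proof $c$ may depend on $\nu$.

\emph{Step 1: few eigenvalues lie near or above $E_*$.} Since $|\partial_zg|\le T$, we have $|\partial_E\Theta|\le CR^2$ wherever $\Theta\ge\theta/4$. As $R=o(d)$, the bound $T\le CR$ extends down to $E_0=E_*-d^{-2}$. Integrate $\im g\le CR\eta$ over $[E_0,K+1]$ and use Markov's inequality. With high probability $A$ has at most $\eta^{1/2}N$ eigenvalues in $[E_0,\infty)$, and by interlacing so does every minor.

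Let $\delta=\eta^{1/3}$, and let $S$ be an independent uniform set of size $s=\lceil\delta N\rceil$. Let $h_x$, $x\in S$, be the columns of $B=H_{S^cS}$. They are i.i.d.\ given $S$ and $A^{(S)}$. For $E\ge E_*$ put
\[
P=\1(A^{(S)}\ge E_0),\qquad Q_E=(1-P)(A^{(S)}-E)^{-1},
\]
so that $\|Q_E\|\le d^2$ and $\|\partial_EQ_E\|\le d^4$. Let $L=d^{1/\gamma}$, and restrict $E$ to a grid of mesh $L^{-10}$ in $[E_*,K+1]$. There are $d^{O(1)}$ grid points, so estimates that fail with probability $O(N^{-c})$ hold at all of them.

\emph{Step 2: the matrix $B^TQ_EB$ is nearly diagonal.} Let $z'=E+\ii\sqrt\delta$. Step 1 and \eqref{rank} give
\[
N^{-1}\|Q_E-G(z')\|_{\rm tr}\le Cd^4\sqrt\delta+\sqrt{\eta/\delta}.
\]
As $T$ decreases with the height, $|g(z')-g(E+\ii\eta)|\le CR\sqrt\delta$. Define $\Gamma_x$ by \eqref{Gamma}, with $z=E+\ii\eta$, $h=h_x$, and $m_y$ equal to $(Q_E)_{yy}$ truncated at modulus $2$. By Lemma \ref{weak} at $z'$, we get as in \eqref{column} that
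\[
E+h_x^TQ_Eh_x=-1/\Gamma_x+O(N^{-c})
\]
for all but a fraction $N^{-c}$ of the $x\in S$.

Let $M$ be the off-diagonal part of $B^TQ_EB$, and let $B'$ be an independent copy of $B$. A random bipartition of $S$ shows that $\E\|M\|_{\infty\to1}\le4\,\E\sup_b\sum_x|\langle h_x,Q_EB'b\rangle|$, where $b$ ranges over $[-1,1]^S$. Symmetrization and contraction, with a vector $\epsilon$ of random signs, bound this by
\[
C\frac s{\sqrt N}\,\E\sup_b\|Q_EB'b\|+C\,\E\|B'^TQ_EB\epsilon\|_1\le Cd^2s\sqrt\delta .
\]
Also $\E\sum_{x,x'\in S}|H_{xx'}|\le Cs\delta\sqrt d$. So we may assume that $\|M\|_{\infty\to1}+\|H_{SS}\|_{\infty\to1}\le s\delta^{1/4}$.

\emph{Step 3: the equation on the sample.} Choose $\phi$ and $\lambda$ as in the statement, with $\|\phi\|$ maximal, as a function of the graph alone. Put $\xi=\sqrt N\phi$, $\psi=P\xi_{S^c}$ and $\mu=f\langle\e,\phi\rangle=O(1)$. By \eqref{eqflat} and Markov's inequality over $S$, with high probability $\|\xi_S\|^2\le ds$, and $\xi_S$ is within $N^{-c}\sqrt s$ of a vector with entries bounded by $\delta^{-1/8}$.

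The rows of the eigenvalue equation outside $S$ give $\xi_{S^c}=\psi-Q_\lambda B\xi_S+O(N^{-c}\sqrt s)$ in norm. Insert this into the rows in $S$, replace $\lambda$ by the nearest grid point $E$, and use Step 2. We obtain
\begin{equation}\label{sample}
\frac1s\sum_{x\in S}1\wedge\big|\xi(x)+\Gamma_x(\langle h_x,\psi\rangle+\mu)\big|\le L^{-5}.
\end{equation}

\emph{Step 4: contraction.} Let $\varphi(t)$ be either $|t|^2\wedge L^2$ or the truncation of $\re t$ to $[-L,L]$. Condition on $S$ and $A^{(S)}$. For fixed $(\psi,\mu)$, the average over $S$ of $\varphi(-\Gamma_x(\langle h_x,\psi\rangle+\mu))$ is within $1/d$ of its expectation, except with probability $2\exp(-cs/(d^2L^4))$. The pair $(\psi,\mu)$ lies in a space of dimension at most $\eta^{1/2}N+1\le N^{-c}s$. A net of mesh $N^{-3}$ therefore makes the estimate uniform in $(\psi,\mu)$.

On the other hand, by Chebyshev's inequality the average of $\varphi(\xi(x))$ over $S$ is within $1/d$ of its average over all vertices. Write $\Xi=\langle h,\psi\rangle$, and let $\E_h$ be the expectation over a fresh column $h$. From \eqref{sample} and \eqref{eqflat} we get
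\[
\langle\e,\phi\rangle=-\re\E_h\Gamma(\Xi+\mu)+O(1/d),\qquad\|\phi\|^2\le\E_h|\Gamma|^2(\Xi+\mu)^2+O(1/d).
\]
The first relation reads $\mu/f=-\mu\re w+O(d^{-1/2})$, so $\mu=O(d^{-1/2})$. By \eqref{mom2} and $\|\psi\|^2\le N\|\phi\|^2$, the second becomes $\|\phi\|^2\le|w|^2\|\phi\|^2+O(1/d)$. Finally, $1-|w|^2\ge c/R$ by \eqref{outside}.
\end{proof}

Thus, if $\theta_\infty>0$, then with high probability the eigenvectors $u_2,\dots,u_{k+1}$ satisfy
\begin{equation}\label{pure}
\|u^\flat\|=o(1)\qquad\text{and}\qquad|\Theta(z)-\theta|\le\eps .
\end{equation}

\subsection{The mass of the Green function on large entries}
Let $\chi$ be either of the functions $\chi_0(t)=t^2$ and $\chi_1(t)=t^2-2+2\cos t$. Both are even and satisfy $\chi(0)=\chi'(0)=0$ and $|\chi''|,|\chi'''|\le4$. Moreover, $t^2-4\le\chi_1(t)\le t^2$, and $\chi_1(t)$ is comparable to $t^2\wedge t^4$. Put
\[
\K(\phi)=\frac1N\sum_j\chi\big(\sqrt N\phi(j)\big),\qquad\text{so that}\qquad|\K(\phi)-\K(\phi')|\le4\|\phi-\phi'\|(\|\phi\|+\|\phi'\|).
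\]
For $\chi=\chi_1$, the quantity $\varrho^{-2}\K(\varrho\phi)$ is a smoothed version of the mass of $\phi$ on the entries above $1/(\varrho\sqrt N)$.

Take $z_1,\dots,z_k\in\mathbf D$ with $\Theta(z_a)\le\theta+\eps$, so that $T(z_a)\ge cR$. For $t\in\C^k$ write $tw=(t_aw(z_a))_a$ and
\[
G_t=\re\sum_at_aG(z_a),\qquad\|t\|_*^2=\sum_a|t_a|^2T(z_a),\qquad\Phi(t)=\E\K(G_t\e_1).
\]

\begin{lemma}\label{rec}
We have
\[
\Phi(t)=d\,\Phi(tw/\sqrt d)+\frac1N\chi\Big(\sqrt N\re\sum_at_aw(z_a)\Big)+O\big(\|t\|_*^2/d+\|t\|_*^3\big).
\]
\end{lemma}
\begin{proof}
A subscript $a$ means evaluation at $z_a$. By \eqref{column}, we may replace $G_a\e_1$ by $\Gamma_a(\e_1-G_a^{(1)}h)$. The coordinate $j=1$ gives the middle term, with an error $O(\|t\|^2d^{-1/2})=O(\|t\|_*^2/d)$.

Fix $j\ne1$ and condition on $A^{(1)}$. Let $\psi_a=\sqrt Nt_aG_a^{(1)}\e_j$, $\Xi_a=h^T\psi_a$ and $\tau^2=N^{-1}\sum_a\|\psi_a\|^2$. By Lemma \ref{diag}(ii) and \eqref{rank}, $\E\tau^3\le C\|t\|_*^3$. Put $X=\re\sum_aw_a\Xi_a=h^T\xi$, where $\xi=\sqrt NG^{(1)}_{tw}\e_j$. Taylor's formula gives
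\[
\chi\Big(\re\sum_a\Gamma_a\Xi_a\Big)=\chi(X)+\chi'(X)\re\sum_aw_a^2\sigma_a\Xi_a+O\Big(\sum_{a,b}|\sigma_a|^2|\Xi_b|^2\Big).
\]
By \eqref{mom}, the error term and $\sigma_a\Xi_aX$ have expectation $O(\tau^2/d)$. For the term $\sin X$ in $\chi_1'$, independence gives
\[
|\E h_y^2(e^{\pm\ii X}-1)|\le\frac{|\xi(y)|}{N\sqrt d}+\frac{C\tau^2}N,\qquad|\E h_yh_{y'}e^{\pm\ii X}|\le\frac{|\xi(y)\xi(y')|}{N^2}\quad(y\ne y').
\]
Summing over $y,y'$ yields $\E\sigma_a\Xi_a\sin X=O(\tau^2/d+\tau^3)$.

Next, $\E e^{\ii X}$ is a product of factors whose distances from $1$ sum to $O(\tau^2)$. Hence
\[
\E\chi(X)=\sum_y\E\chi(h_y\xi(y))+O(\tau^2\wedge\tau^4)=p\sum_y\chi(\xi(y)/\sqrt d)+O(p\tau^2+\tau^3).
\]
Average over $j$ and over the minor. By \eqref{rank}, the main term becomes $d\,\Phi(tw/\sqrt d)+O(N^{-c}\|t\|^2)$.
\end{proof}

The spectral parameter and the coefficients in \eqref{Psi} depend on the graph. We therefore need a concentration estimate that is uniform in both.

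\begin{lemma}\label{quenched}
Let $\varrho\in(0,1]$ be deterministic. With high probability, for all $z_1,\dots,z_k$ as above and all $(t_x)_{x\in\cS}$ in $\C^k$ with $\sum_x\|t_x\|_*^2\le9$, the vector $\phi=d^{-1/2}\sum_{x\in\cS}\sum_{y\sim x}G^{(\cS)}_{t_x}\e_y$ satisfies
\begin{equation}\label{eqq}
\varrho^{-2}\K(\varrho\phi)=\sum_{x\in\cS}D_x\,\varrho^{-2}\Phi(\varrho t_x/\sqrt d)+O(\eps+\varrho).
\end{equation}
The implicit constant does not depend on $\eps,\nu,\varrho$. For $\chi=\chi_0$ the error is $O(\eps)$, by homogeneity.
\end{lemma}
\begin{proof}
Fix a set $S$ with $|S|\le\sqrt d$, and condition on the numbers $n_x\le3d$ of neighbours of $x\in S$ outside $S$. We prove \eqref{eqq} and $\|\phi\|\le C$ for $S$ and fixed parameters, with failure probability $O(N^{-c\eps^2})$. This suffices, for the following reasons.
\begin{itemize}
\item The probabilities that $n_x\ge D_*-\frac12\log d$ for all $x\in S$ sum over $S$ to at most $\exp(\E|\cS|)=N^{o(1)}$.
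\item There are $O(N^{k\nu})$ choices of $(z_a)$, and we take $\nu\ll\eps^2/k$.
\item A net of mesh $1/d$ for $(t_x)$ has $N^{o(1)}$ points. By linearity, the bound $\|\phi\|\le C$ extends from the net to the whole ball. Both sides of \eqref{eqq} are then Lipschitz in $(t_x)$.
\end{itemize}

We first show that $\widehat\Phi(t)=N^{-1}\sum_y\K(G_t\e_y)$ concentrates. Let $M_{jy}=N^{-1/2}\chi'(\sqrt N(G_t)_{jy})$, so that $\|M\|_{\rm HS}\le C\|t\|\sqrt N/\eta$. Since $G-G^{(x)}=G\e_x\e_x^TG/G_{xx}$, removing the vertex $x$ changes $\widehat\Phi(t)$ by at most
\[
\frac CN\sum_a|t_a|\,\Big|\frac{(G_aMG_a)_{xx}}{(G_a)_{xx}}\Big|+\frac{C\|t\|^2}{N\eta^2}.
\]
As $|1/G_{xx}|\le C(1+D_x/d)/\eta$, Efron--Stein gives $\var\widehat\Phi(t)\le\|t\|^4\eta^{-C}/N$. So $\|t\|^{-2}(\widehat\Phi(t)-\Phi(t))$ is negligible. By \eqref{rank}, the same is true with $G^{(S)}$ in place of $G$. Similarly, by Lemma \ref{diag}(ii), $\|G^{(S)}_a\e_y\|^2\le CT(z_a)$ for all but a negligible fraction of the $y$. Condition on a minor with these properties.

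Up to a negligible event, the outer endpoints $y_1,\dots,y_n$ of the edges leaving $S$ are i.i.d.\ uniform in $S^c$. If the $i$th edge starts at $x$, put
\[
t^i=\varrho t_x/\sqrt d,\qquad\tau_i=\|t^i\|_*,\qquad g_i=G^{(S)}_{t^i}\e_{y_i},\qquad\phi_i=\sum_{l<i}g_l .
\]
Then $\phi_{n+1}=\varrho\phi$, $\sum\tau_i^2\le C\varrho^2$ and $\tau_i^2\le C\varrho^2/d$. Taylor's formula gives $|\chi(a+b)-\chi(a)-\chi(b)-\chi'(a)b|\le Cb^2(1\wedge|a|)$. Hence
\[
\K(\phi_{i+1})-\K(\phi_i)=\K(g_i)+N^{-1/2}\langle\chi'(\sqrt N\phi_i),g_i\rangle+O(\mathcal E_i),\qquad\mathcal E_i=\sum_jg_i(j)^2\big(1\wedge\sqrt N|\phi_i(j)|\big).
\]
Given the past, the linear term has $L^2$ norm $O(\|\phi_i\|\|t^i\|\eta^{-1}N^{-1/2})$, so it is $\varrho^2$ times a negligible variable. Outside a negligible event, $\K(g_i),\mathcal E_i\le\|g_i\|^2\le C\tau_i^2$. Taking $\chi=\chi_0$, we deduce that $\|\phi_i\|\le C\varrho$ for all $i$.

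The conditional mean of $\K(g_i)$ is $\Phi(t^i)+O(N^{-c}\tau_i^2)$. By the symmetry of $G^{(S)}$, that of $\mathcal E_i$ is at most $C\tau_i^2(\|\phi_i\|+N^{-c})$. Truncate both variables at $C\tau_i^2$ and apply Azuma's inequality. Their sums differ from the sums of their conditional means by $O(\eps\varrho^2)$, except with probability $Ce^{-c\eps^2d}+O(N^{-c})$.
\end{proof}

\subsection{Conclusion}
Apply Lemma \ref{quenched} with $k=1$ and $\chi=\chi_0$ to the real and imaginary parts. This gives $\|G^{(\cS)}Ay\|^2=(2+O(\eps))T\|y\|^2$ for all $y\in\R^\cS$. Since $\|\Psi\|\le3$, it follows that
\begin{equation}\label{coef}
T(z)\|u_\cS\|^2\le9\qquad\text{whenever }\Theta(z)\le\theta+\eps .
\end{equation}
So, up to $o(1)$ in norm, $\re\Psi$ is one of the vectors $\phi$ of Lemma \ref{quenched}.

Iterate Lemma \ref{rec} $r_0=\lceil R\ell\rceil$ times. As $r_0=o(d)$ and $|w|\le1+C/d$, the accumulated error is $o(\|t\|_*^2)+O(\|t\|_*^3)$. Consider the remainder $d^{r_0}\Phi(tw^{r_0}d^{-r_0/2})$ for $\|t\|_*\le1$. If $\chi=\chi_1$, it is $o(\|t\|_*^2)$, because $\chi_1(y)\le y^4$ and $d^{r_0}\ge N^\ell$. If $\chi=\chi_0$ and $\Theta(z_a)\ge c$, the same holds because $|w_a|^{r_0}\to0$. In these two cases \eqref{eqq} becomes
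\begin{equation}\label{final}
\varrho^{-2}\K(\varrho\phi)=2\sum_{x\in\cS}\sum_{r=1}^{r_0}\xi_{xr}^2\;\widetilde\chi\big(\varrho\sqrt{N/d^r}\,\xi_{xr}\big)+O(\eps+\varrho),
\end{equation}
where $\xi_{xr}=\re\sum_at_{xa}w_a^r$ and $\widetilde\chi(y)=\chi(y)/y^2$.

\emph{The case $\theta_\infty>0$.} Let $u=\sum c_au_{a+1}$ and $t_{xa}=-c_au_{a+1}(x)$, and let $z_a$ be the point attached to $u_{a+1}$. By \eqref{pure} and \eqref{coef}, we have $\|u-\phi\|=o(1)$ and $\sum_x\|t_x\|^2\le C/R$. By \eqref{outside} and \eqref{pure},
\[
\xi_{xr}=(-1)^re^{-\theta r/(2R)}\sum_at_{xa}+O\big(\eps\|t_x\|e^{-\theta r/(4R)}\big).
\]
With $\chi=\chi_0$, \eqref{final} gives $(2R/\theta)\sum_x(\sum_at_{xa})^2=1+O(\eps)$.

Now take $\chi=\chi_1$. Let either $\varrho=N^{(\alpha-1)/2}$ with $\alpha\in(0,1)$ fixed, or $\varrho$ be fixed and $\alpha=1$. The terms with $|\xi_{xr}|\le d^{-2}$ or $|r-\alpha R|\le10$ contribute $o(1)$ to \eqref{final}. In all other terms, $\widetilde\chi=\1(r\le\alpha R)+o(1)$. We sum the geometric series and recall that $\eps$ was arbitrary. The result is
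\begin{equation}\label{smooth}
\sum_xu(x)^2\,\widetilde\chi_1\big(\varrho\sqrt Nu(x)\big)=1-e^{-\theta\alpha}+O(\varrho)+o_\P(1).
\end{equation}
Since $0\le\widetilde\chi_1\le1$ and $1-4/y^2\le\widetilde\chi_1(y)\le y^2$, comparing nearby values of $\alpha$ gives \eqref{p1}. Taking $\varrho=M^{-1/2}$ gives the upper bound in \eqref{p2}. The lower bound follows from \eqref{p1}.

\emph{The case $\theta_\infty=0$.} Let $u$ be any nontrivial eigenvector, and take $\chi=\chi_1$ and $\varrho$ fixed. If $\Psi\ne0$, then $R/T\le2\eps$. By \eqref{coef}, the terms with $r\le R$ contribute $O(\eps)$ to \eqref{final}, and the others contribute $o(1)$. Hence $\varrho^{-2}\K(\varrho\re\Psi)=O(\eps+\varrho)$.

If $\|u^\flat\|\ge\eps$, then Lemma \ref{decomp}, \eqref{mean} and Proposition \ref{gauss} give $\W(\sqrt Nu^\flat/\|u^\flat\|)=o(1)$. In all cases, therefore, $\varrho^{-2}\K(\varrho u^\flat)=O(\eps+\varrho^2)$ with an absolute constant. Since $\chi_1(a+b)\le C(\chi_1(a)+\chi_1(b))$, we obtain \eqref{smooth} with $\alpha=1$, for $u$ and for unit combinations of $k$ nontrivial eigenvectors. This gives \eqref{p2}, and then \eqref{p1}. The proof of Theorem \ref{profile} is complete.

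\section{Proof of Theorem \ref{main}}\label{s6}

We keep the assumptions of Section \ref{s5}, so that Theorem \ref{all}(i) is proved at the same time. Let $\mathbf u$ be the $N\times k$ matrix of the eigenvectors in question, with rows $\mathbf u(j)\in\R^k$.

\subsection{The Gaussian background}
By polarization, \eqref{p1} gives
\begin{equation}\label{matrix}
\sum_j\mathbf u(j)\mathbf u(j)^T\,\1\big(\|\mathbf u(j)\|^2\ge N^{-\alpha}\big)=(1-e^{-\theta\alpha})I_k+o_\P(1).
\end{equation}
Indeed, at most $kN^\alpha$ rows are counted here. For any unit combination of the columns, its entries in these rows with square below $N^{-\alpha'}$, where $\alpha'>\alpha$, carry mass $o(1)$. So the cutoff on the row may be replaced by the cutoff in \eqref{p1}.

Choose $\alpha_N\uparrow1$ so slowly that \eqref{matrix} holds at $\alpha_N$ and $N^{1-\alpha_N}\ge d^2$. By monotonicity, \eqref{matrix} then holds uniformly on $[0,\alpha_N]$. Let
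\[
I=\{j:\|\mathbf u(j)\|^2\ge N^{-\alpha_N}\},\qquad X=e^{\theta/2}\sqrt N\,\mathbf u_{I^c},
\]
so that $|I|\le kN/d^2$.

We check the hypotheses of Proposition \ref{gauss} for any small fixed $\zeta$. The first two conditions in \eqref{hyp} follow from \eqref{matrix}, \eqref{mean} and $|I|=o(N)$. By \eqref{p2} and \eqref{matrix}, for each fixed $M$ we have
\[
\|X_U\|_N^2\le CM^2|U|/N+CM^{-1/2}+o_\P(1)
\]
uniformly in $U$. This gives the third condition with $\gamma=1/10$. Finally, the rows of $H$ have $\ell^1$ norm $O(\sqrt d)$. So removing the rows in $I$ creates a residual of $\ell^1$ norm $O(\sqrt{dN|I|})=o(N)$. Hence $\W(X)=o_\P(1)$.

Condition on $\mathbf u$. Since the preceding estimates hold in probability, we may treat them as deterministic. Let $Z=(\mathbf z_1,\dots,\mathbf z_k)$ be independent of $\mathbf u$. Matching the rows outside $I$, we find a permutation $\pi_0$, fixing $I$ pointwise, with
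\[
\big\|\sqrt N\mathbf u-\pi_0\big(e^{-\theta/2}Z+\sqrt N\mathbf u_I\big)\big\|_N=o_\P(1).
\]
Now apply an independent uniform permutation, which does not change the law of $\mathbf u$, and use \eqref{relabel}. Put $y(i)=(\sum_bt_{ab}v_b(i))_a\in\R^k$. We find that $\sum t_{ab}\sqrt N\langle v_b,u_{a+1}\rangle$ has asymptotically the law of
\begin{equation}\label{split}
e^{-\theta/2}\sum_{a,b}t_{ab}\langle v_b,\mathbf z_a\rangle+\sum_jq_{\pi(j)j},\qquad q_{ij}=\sqrt N\langle y(i),\mathbf u(j)\rangle\1(j\in I),
\end{equation}
where $\pi$ is uniform and independent of $Z$.

\subsection{The large entries}
Let $V_i^2=N\sum_bv_b(i)^2$ and $n_{ij}=V_i\|\mathbf u(j)\|\1(j\in I)$. Then $|q_{ij}|\le Cn_{ij}$ and $\sum_iq_{ij}=0$. The profile in \eqref{matrix} is continuous in $\alpha$. So for each fixed $M$, the rows with $M^{-1}\le n_{ij}\le M$ carry mass $o(1)$, uniformly in $i$. Therefore
\begin{equation}\label{gap}
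\frac1N\sum_{i,j}n_{ij}\wedge n_{ij}^3\longrightarrow0 .
\end{equation}

Let $q'_{ij}=q_{ij}\1(n_{ij}\le1)$. By \eqref{gap}, replacing $q$ by $q'$ changes \eqref{split} with probability $o(1)$, and
\[
\sum_j\Big|\frac1N\sum_iq_{ij}'\Big|\to0,\qquad\frac1N\sum_{i,j}|q'_{ij}|^3\to0 .
\]
Moreover, $\sum_i(N^{-1}\sum_jq'_{ij})^2\le C|I|/N\to0$. Let $\widehat q$ be the array $q'$ centered in its rows and columns. Then $\sum_jq'_{\pi(j)j}$ has mean $o(1)$ and variance
\[
\varsigma^2=\frac1{N-1}\sum_{i,j}\widehat q_{ij}^{\,2}=\frac1N\sum_{i,j}q_{ij}'^2+o(1)=\sum_i\|y(i)\|^2\big((1\vee V_i^2)^{-\theta/\log N}-e^{-\theta}\big)+o(1),
\]
where the last step uses \eqref{matrix}. By Bolthausen's theorem \cite{Bol}, the Kolmogorov distance from this sum to the Gaussian with the same mean and variance is at most $CN^{-1}\sum|\widehat q_{ij}|^3/\varsigma^3=o(\varsigma^{-3})$. Along subsequences with $\varsigma\to0$, the sum tends to zero in probability.

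Hence \eqref{split} is asymptotically a centered Gaussian with variance $\sum_i\|y(i)\|^2(1\vee V_i^2)^{-\theta/\log N}$. This is the law of $\sum t_{ab}\langle\widetilde v_b,\mathbf z_a\rangle$, where $\widetilde v_b(i)=v_b(i)(1\vee V_i^2)^{-\theta/(2\log N)}$. Finally,
\[
|\widetilde v_b(i)-v_b^\theta(i)|\le\frac{\theta|v_b(i)|}{\log N}\log\frac{V_i}{\sqrt N|v_b(i)|}\le\frac{\theta V_i}{\sqrt N\log N},
\]
so $\|\widetilde v_b-v_b^\theta\|\to0$. The parameters $d$, $v_b$ and $t_{ab}$ were arbitrary sequences, so the convergence is uniform. This proves Theorem \ref{main} and Theorem \ref{all}(i).

\subsection{Proof of Corollary \ref{cor}}
The condition in (i) says that $\theta\to0$. It is sufficient because $\|v^\theta-v\|\le\theta$ on $\mathbb S_\perp$. It is necessary because $v=(\e_1-\e_2)/\sqrt2$ has $\|v^\theta\|^2=e^{-\theta}+o(1)$. For (ii), let $v_x$ be the normalized projection of $\e_x$ onto $\e^\perp$, and use $\langle\e,u_{a+1}\rangle=O(d^{-1/2})$.

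{\small
\begin{thebibliography}{99}
\bibitem{ADK1} J.~Alt, R.~Ducatez and A.~Knowles, \emph{Delocalization transition for critical Erd\H os--R\'enyi graphs}, Comm. Math. Phys. 388 (2021).
\bibitem{ADK2} J.~Alt, R.~Ducatez and A.~Knowles, \emph{The completely delocalized region of the Erd\H os--R\'enyi graph}, Electron. Commun. Probab. 27 (2022).
\bibitem{ADK3} J.~Alt, R.~Ducatez and A.~Knowles, \emph{Poisson statistics and localization at the spectral edge of sparse Erd\H os--R\'enyi graphs}, Ann. Probab. 51 (2023).
\bibitem{ADK4} J.~Alt, R.~Ducatez and A.~Knowles, \emph{Localized phase for the Erd\H os--R\'enyi graph}, Comm. Math. Phys. 405 (2024).
\bibitem{BS} \'A.~Backhausz and B.~Szegedy, \emph{On the almost eigenvectors of random regular graphs}, Ann. Probab. 47 (2019).
\bibitem{BvH} A.~Bandeira and R.~van Handel, \emph{Sharp nonasymptotic bounds on the norm of random matrices with independent entries}, Ann. Probab. 44 (2016).
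\bibitem{BKY} R.~Bauerschmidt, A.~Knowles and H.-T.~Yau, \emph{Local semicircle law for random regular graphs}, Comm. Pure Appl. Math. 70 (2017).
\bibitem{Bol} E.~Bolthausen, \emph{An estimate of the remainder in a combinatorial central limit theorem}, Z. Wahrsch. Verw. Gebiete 66 (1984).
\bibitem{BLM} S.~Boucheron, G.~Lugosi and P.~Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.
\bibitem{BCHHK} P.~Bourgade, G.~Cipolloni, J.~Henheik, J.~Huang and A.~Knowles, \emph{Bulk universality for Erd\H os--R\'enyi graphs with diverging mean degree}, arXiv:2612.28928.
\bibitem{BHY} P.~Bourgade, J.~Huang and H.-T.~Yau, \emph{Eigenvector statistics of sparse random matrices}, Electron. J. Probab. 22 (2017).
\bibitem{BT} J.~Bourgain and L.~Tzafriri, \emph{Invertibility of ``large'' submatrices with applications to the geometry of Banach spaces and harmonic analysis}, Israel J. Math. 57 (1987).
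\bibitem{Cha} S.~Chatterjee, \emph{A simple invariance theorem}, arXiv:math/0508213.
\bibitem{DMS} A.~Dembo, A.~Montanari and S.~Sen, \emph{Extremal cuts of sparse random graphs}, Ann. Probab. 45 (2017).
\bibitem{EYY} L.~Erd\H os, H.-T.~Yau and J.~Yin, \emph{Rigidity of eigenvalues of generalized Wigner matrices}, Adv. Math. 229 (2012).
\bibitem{FG} N.~Fournier and A.~Guillin, \emph{On the rate of convergence in Wasserstein distance of the empirical measure}, Probab. Theory Related Fields 162 (2015).
\bibitem{HHW} Y.~He, J.~Huang and C.~Wang, \emph{Extremal eigenvectors of sparse random matrices}, arXiv:2501.16444.
\bibitem{HHY} Y.~He, J.~Huang and H.-T.~Yau, \emph{Gaussian waves and edge eigenvectors of random regular graphs}, preprint, 2025.
\bibitem{HK1} J.~Henheik and A.~Knowles, \emph{Bernoulli flow for Erd\H os--R\'enyi graphs}, arXiv:2609.15566.
\bibitem{HK2} J.~Henheik and A.~Knowles, \emph{Optimal eigenstate thermalization by relabelling}, arXiv:2612.50453.
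\bibitem{JR} S.~Janson and A.~Ruci\'nski, \emph{The deletion method for upper tail estimates}, Combinatorica 24 (2004).
\bibitem{MY} J.~Marcinek and H.-T.~Yau, \emph{High dimensional normality of noisy eigenvectors}, arXiv:2005.08425.
\end{thebibliography}}

\end{document}
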